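\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Gr}{\mathfrak{G}}
\newcommand{\Ha}{\mathcal{H}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\lam}{\lambda}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{cor}{Corollary}[section]
\numberwithin{equation}{section}

\title{The rate of escape of random walks on the Grigorchuk and Hanoi towers groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We bound word length in branch groups in terms of sections, and use the bound to compute speed exponents. Every symmetric, finitely supported, generating random walk has speed exponent $0.6515\ldots$ on the first Grigorchuk group and $\log 3/\log 5$ on the Hanoi towers group. The same bound determines the growth type of the first Grigorchuk group: it is exactly $\exp(r^{\alpha_0})$, where $\alpha_0=0.7674\ldots$ is Bartholdi's exponent.
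\end{abstract}

\keywords{branch group, Grigorchuk group, Hanoi towers group, intermediate growth, random walk, rate of escape.}
\subjclass[2020]{60B15, 20F65, 20E08.}

\maketitle

\section{Introduction}

Let $G$ be a finitely generated group with word length $|\cdot|$ and balls $B(r)$. Consider the random walk $X_n=\xi_1\cdots\xi_n$ whose steps are independent with law $\mu$. Following Thompson \cite{Tho}, we call the walk \emph{adapted} if $\mu$ is symmetric and its support is a finite generating set. We are interested in how far such a walk travels.

\begin{definition}[Speed exponent]
A random walk has speed exponent $\beta$ if $\log \E|X_n|/\log n\to\beta$.
\end{definition}

On an infinite group the exponent is at least $1/2$, by a theorem of Lee and Peres \cite{LP}. Thompson \cite{Tho} obtained the value $1/2$ for many polycyclic and metabelian groups, and it is now known for all infinite polycyclic groups \cite{PZ,BTZ}. Amir and Vir\'ag \cite{AV} and Brieussel and Zheng \cite{BZ} constructed groups realizing all the other possible values.

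For the classical self-similar groups the problem has been harder. Thompson raised it in \cite[Section 2]{Tho}, where he conjectured lower bounds coming from Schreier graphs and singled out the Hanoi towers group. There are good tools for estimating the entropy $H(X_n)$ on such groups \cite{BV,AAMV}. But entropy gives only the upper bound $\E|X_n|\leq C\sqrt{nH(X_n)}$. To do better one must find short words for typical elements, and this is what we do here.

The first Grigorchuk group $\Gr$ acts on the rooted binary tree. It is generated by the automorphism $a$ which exchanges the two principal subtrees, together with
\begin{align}\label{eqn:grig}
b=(a,c),\qquad c=(a,d),\qquad d=(1,b).
\end{align}
Let $\lam_0=2.4675\ldots$ be the real root of $x^3=x^2+2x+4$, and put
\begin{align*}
\alpha_0=\frac{\log 2}{\log\lam_0}=0.7674\ldots,\qquad
\beta_0=\frac{\log\lam_0}{\log 4}=0.6515\ldots.
\end{align*}
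Entropy and growth estimates confine the exponent on $\Gr$ to the interval $[\beta_0,3/4]$; see Erschler and Zheng \cite{EZ}. We know of no better bounds. We show that the lower end is correct.

\begin{theorem}\label{thrm:speed}
For every adapted random walk on $\Gr$ there are $c,C>0$ such that, for $n\geq2$,
\begin{align*}
c\,n^{\beta_0}\leq \E|X_n|\leq C\,n^{\beta_0}(\log n)^{1-\beta_0}.
\end{align*}
In particular the speed exponent exists and equals $\beta_0$ for every adapted walk.
\end{theorem}

Short words also give lower bounds on volume. Grigorchuk \cite{Gri84} proved that $\Gr$ has intermediate growth, with $|B(r)|\geq\exp(c\sqrt r)$. Leonov \cite{Leo} and Bartholdi \cite{Bar01} improved the exponent $1/2$ slightly. In the other direction, Bartholdi \cite{Bar98} proved $|B(r)|\leq\exp(Cr^{\alpha_0})$. Bartholdi and Erschler \cite{BE} showed that certain extensions of $\Gr$ have exactly this growth. For $\Gr$ itself, Erschler and Zheng \cite{EZ} proved $|B(r)|=\exp(r^{\alpha_0+o(1)})$ by constructing random walks with non-trivial Poisson boundary. To our knowledge the growth type has remained open. We determine it by an elementary argument which does not use their theorem.

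\begin{theorem}\label{thrm:growth}
There are $c,C>0$ such that the balls of $\Gr$ satisfy, for $r\geq1$,
\begin{align*}
\exp(c\,r^{\alpha_0})\leq |B(r)|\leq \exp(C\,r^{\alpha_0}).
\end{align*}
\end{theorem}

Our last result concerns the Hanoi towers group $\Ha$ on three pegs \cite{GS}. Thompson conjectured a lower bound $n^{\log2/\log5}$, the displacement on the Sierpi\'nski graph. That bound already follows from \cite{LP}. The true exponent is larger, and is half the spectral dimension of the gasket.

\begin{theorem}\label{thrm:hanoi}
Every adapted random walk on $\Ha$ has speed exponent $\log3/\log5$. More precisely, for every $\epsilon>0$ and $n\geq1$,
\begin{align*}
c\,n^{\log3/\log5}\leq \E|X_n|\leq C_\epsilon\, n^{\log3/\log5+\epsilon}.
\end{align*}
\end{theorem}

\textit{Remark.} The new parts of these theorems are the upper bounds on speed and the lower bound on growth. All three come from one estimate on word length, Theorem \ref{thrm:length}. Its proof combines the classical double commutator argument for branch groups \cite{Gri00} with short elements that act in the same way below all vertices of a level. For $\Gr$ these elements come from the substitution of Bartholdi and Erschler \cite{BE}, which is also central in \cite{EZ}. The probabilistic part counts crossings of Schreier graphs, in the spirit of \cite{AV,AAMV,MNZ}.

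We prove the word length estimate in Section \ref{sec:length} and check its hypotheses for the two groups in Sections \ref{sec:grig} and \ref{sec:hanoi}. Theorem \ref{thrm:growth} is proved in Section \ref{sec:grig}. Random walks enter in Section \ref{sec:walk}. The final section gives a further application and lists what remains open.

\section{A word length estimate for branch groups}\label{sec:length}

The aim of this section is to bound the length of an element by the lengths of its sections. We first fix notation.

Let $L_k$ be the set of words of length $k$ over $\{0,\ldots,q-1\}$, viewed as the $k$th level of a rooted tree. Automorphisms act on the right. The \emph{section} $g_v$ of $g$ at $v$ is defined by $(vw)\cdot g=(v\cdot g)(w\cdot g_v)$, so that
\begin{align}\label{eqn:section}
(gh)_v=g_v\,h_{v\cdot g}.
\end{align}
An automorphism fixing $L_1$ is written $(g_0,\ldots,g_{q-1})$. We use $g^h=h^{-1}gh$ and $[g,h]=g^{-1}h^{-1}gh$. Let $v*g$ be the automorphism which acts as $g$ below $v$ and trivially elsewhere. Then
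\begin{align}\label{eqn:conj}
(v*g)^h=(v\cdot h)*g^{h_v}.
\end{align}
For $T\subseteq L_k$ put $T*g=\prod_{v\in T}v*g$. The factors commute.

A group $G$ of automorphisms is \emph{self-similar} if it contains all sections of its elements. We write $\St(k)$ for the subgroup of $G$ fixing $L_k$ pointwise. We say that $G$ is \emph{regular branch} over $K$ if $G$ is transitive on each level, $K$ is a normal subgroup of finite index, and $i*K\leq K$ for each letter $i$. In that case $v*K\leq K$ for every vertex $v$.

\begin{definition}[Property (A)]
The subgroup $K$ has property (A) if it has a finite symmetric generating set $Z$ such that $i*z\in Z\,[K,K]$ for every $z\in Z$ and every letter $i$.
\end{definition}

If $K$ is finitely generated and $K/[K,K]$ is finite, then (A) holds: let $Z$ meet every coset of $[K,K]$.

\begin{definition}[Diagonals]
The group $G$ has diagonals of rate $\lam$ if there are a constant $C$ and a finite set $\Theta$ of $p$-tuples of elements of $G$ with the following properties.
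\begin{enumerate}
\item Each tuple in $\Theta$ generates a subgroup of finite index.
\item For each $j\geq0$ there are $t_{j,1},\ldots,t_{j,p}\in\St(j)$, of length at most $C\lam^j$, such that for every $v\in L_j$ the tuple of their sections at $v$ belongs to $\Theta$.
\end{enumerate}
We call this tuple the type of $v$.
\end{definition}

\begin{theorem}\label{thrm:length}
Let $G$ be finitely generated, self-similar and regular branch over a subgroup $K$ with property (A). Suppose that $G$ has diagonals of rate $\lam$. If $\Lambda\geq\lam$ and $\Lambda>q$, then there is a constant $C$ such that
\begin{align*}
|g|\leq C\Lambda^k\Big(1+\max_{v\in L_k}|g_v|\Big)
\end{align*}
for all $g\in G$ and $k\geq0$.
\end{theorem}

The idea is as follows. An element supported $m$ levels down is a product of only $O(m)$ conjugates of generators, although the conjugators are long. The diagonals perform one conjugation below many vertices of level $j$ at once. So, when we pass from level $j$ to level $j+m$, the long conjugators contribute an additive cost, and the multiplicative cost is only $O(mq^m)$.

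Let $H$ be the intersection of the subgroups generated by the tuples in $\Theta$. It has finite index in $G$.

\begin{lemma}\label{lem:conjugates}
There are a finite symmetric generating set $Y$ of $K$ and a constant $C_0$ with the following property. For all $m\geq1$, $w\in L_m$ and $y\in Y$,
\begin{align}\label{eqn:product}
w*y=y_1^{h_1}\cdots y_N^{h_N}
\end{align}
for some $N\leq C_0m$, $y_i\in Y$ and $h_i\in H$.
\end{lemma}

\begin{proof}
Take $Z$ as in (A). For $g\in K$ let $\nu(g)$ be the least number of $G$-conjugates of elements of $Z$ whose product is $g$. The function $\nu$ is subadditive and is invariant under inversion and conjugation. Hence $\nu([g,h])\leq2\nu(g)$ for $h\in G$.

Since $G$ is infinite, $Z$ contains an element $z_0\neq1$. It moves some vertex on each level $m\geq m_0$. By transitivity, every vertex $w$ of such a level is moved by a conjugate $x$ of $z_0$. Let $r,s\in K$ and put $u=w*r$, $u'=w*s$. Then $[x,u]=(u^{-1})^xu$. The factor $(u^{-1})^x$ is supported below $w\cdot x\neq w$, so it commutes with $u$ and $u'$. Therefore
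\begin{align*}
[[x,u],u']=[u,u']=w*[r,s],
\end{align*}
and $\nu(w*[r,s])\leq4$. Only finitely many vertices lie above level $m_0$. It follows that $\sup_w\nu(w*\kappa)<\infty$ for each fixed $\kappa\in[K,K]$.

For each $z\in Z$ and each letter $i$, fix an expression $i*z=z'\kappa$ with $z'\in Z$ and $\kappa\in[K,K]$. Then $(wi)*z=(w*z')(w*\kappa)$. Only finitely many $\kappa$ occur, so induction on $m$ gives $\nu(w*z)\leq Cm$ for all $w\in L_m$, $m\geq1$ and $z\in Z$.

Choose a finite set $R\ni1$ with $G=RH$, and let $Y=\{z^r:z\in Z,\ r\in R\}$. Every $G$-conjugate of an element of $Z$ is an $H$-conjugate of an element of $Y$. Each $y\in Y$ is a fixed word in $Z$, so the lemma follows.
\end{proof}

Put
\begin{align*}
D(j)=\max\{|T*y|\ :\ T\subseteq L_j,\ y\in Y\}.
\end{align*}
The next lemma is the main step.

\begin{lemma}\label{lem:parallel}
There is a constant $C$ with $D(j)\leq C\Lambda^j$ for all $j\geq0$.
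\end{lemma}

\begin{proof}
Fix $m\geq1$. For each $w\in L_m$ and $y\in Y$ choose an expression \eqref{eqn:product}. For each $\theta\in\Theta$ write each of the conjugators $h_i$ as a word in the entries of $\theta$. These finitely many choices do not depend on $j$.

Let $T\subseteq L_{j+m}$ and $y\in Y$. For $w\in L_m$ and $\theta\in\Theta$ set
\begin{align*}
U=U(w,\theta)=\{v\in L_j\ :\ vw\in T \text{ and $v$ has type }\theta\}.
\end{align*}
Then $T*y$ is the product of the $|\Theta|q^m$ elements $U(w,\theta)*(w*y)$.

Fix $w$ and $\theta$. In the word chosen for $h_i$, replace the entries of $\theta$ by $t_{j,1},\ldots,t_{j,p}$, and call the result $\hat h_i$. This element lies in $\St(j)$ and has section $h_i$ at every vertex of type $\theta$. Its length is at most $C_m\lam^j$, where $C_m$ does not depend on $j$. By \eqref{eqn:conj} we have $(U*y_i)^{\hat h_i}=U*y_i^{h_i}$. Thus
\begin{align*}
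U*(w*y)=(U*y_1)^{\hat h_1}\cdots(U*y_N)^{\hat h_N}.
\end{align*}
Adding up lengths, we obtain
\begin{align}\label{eqn:recursion}
D(j+m)\leq C_0|\Theta|\,m\,q^m\big(D(j)+2C_m\lam^j\big).
\end{align}

Neither $C_0$ nor $\Theta$ depends on $m$. Since $\Lambda>q$, we can fix $m$ with $C_0|\Theta|mq^m\leq\Lambda^m/2$. As $\lam\leq\Lambda$, inequality \eqref{eqn:recursion} then gives
\begin{align*}
\frac{D(j+m)}{\Lambda^{j+m}}\leq\frac12\cdot\frac{D(j)}{\Lambda^j}+C_m.
\end{align*}
Hence $D(j)/\Lambda^j$ is bounded.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thrm:length}]
Suppose first that $g$ fixes $L_j$, and that each $g_v$, $v\in L_j$, is a word of length at most $\ell$ in $Y$. Applying the first letters of all these words, then the second letters, and so on, we write $g$ as a product of at most $\ell|Y|$ elements of the form $T*y$. Therefore
\begin{align}\label{eqn:Kcase}
|g|\leq C\ell\Lambda^j.
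\end{align}

For the general case fix a finite transversal of $K$ in $G$, and let $\bar g$ be the representative of $Kg$. Let $g^{(j)}$ be the automorphism which agrees with $g$ on $L_j$ and has section $\overline{g_v}$ at each $v\in L_j$. Then $g^{(0)}=\bar g$, and
\begin{align*}
g=\big(g\,(g^{(k)})^{-1}\big)\big(g^{(k)}(g^{(k-1)})^{-1}\big)\cdots\big(g^{(1)}(g^{(0)})^{-1}\big)\,\bar g.
\end{align*}
The first factor fixes $L_k$ and has sections $g_v\overline{g_v}^{\,-1}\in K$. Since $K$ has finite index, their $Y$-lengths are at most $C(1+|g_v|)$.

The factor $g^{(j+1)}(g^{(j)})^{-1}$ fixes $L_j$, and its section at $v\in L_j$ is $h^{(1)}\bar h^{-1}$, where $h=g_v$. This section lies in $K$, because $h^{(1)}h^{-1}\in K\times\cdots\times K\leq K$. It takes only finitely many values as $h$ ranges over $G$. Now apply \eqref{eqn:Kcase} to each factor and sum the geometric series.
\end{proof}

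\section{The first Grigorchuk group}\label{sec:grig}

We use the following standard facts; see \cite[Chapter VIII]{dlH}. The group $\Gr$ is an infinite self-similar torsion group. Its generators are involutions, and $\{1,b,c,d\}$ is a subgroup. It is regular branch over the normal closure $K$ of $(ab)^2$, which has index $16$. The group $K/[K,K]$ is finitely generated, abelian and torsion, hence finite. So $K$ has property (A).

\begin{lemma}\label{lem:grig_diag}
The group $\Gr$ has diagonals of rate $\lam_0$.
\end{lemma}

\begin{proof}
Consider positive words in the three syllables $\mathsf b=ab$, $\mathsf c=ac$, $\mathsf d=ad$, and the substitution of \cite{BE},
\begin{align*}
\zeta(\mathsf b)=\mathsf{bdc},\qquad\zeta(\mathsf c)=\mathsf{bb},\qquad\zeta(\mathsf d)=\mathsf{cc}.
\end{align*}
From \eqref{eqn:grig} we compute
\begin{align*}
\mathsf{bdc}=b^a\,d\,c^a\,a=(b,aba)\,a,\qquad \mathsf{bb}=b^ab=(ca,ac),\qquad \mathsf{cc}=c^ac=(da,ad).
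\end{align*}
After conjugation by the tree automorphism $(a,1)$, these become $(\mathsf b,\mathsf b)\,a$, $(\mathsf c,\mathsf c)$ and $(\mathsf d,\mathsf d)$.

Call a word \emph{even} if each syllable occurs in it an even number of times. Since $a$ commutes with every automorphism of the form $(g,g)$, an even word $W$ satisfies
\begin{align*}
\zeta(W)=(W^a,W),\qquad \zeta(W)^a=(W,W^a).
\end{align*}
The word $\zeta(W)$ is again even. By induction, using $\zeta^{j+1}(W)=\zeta^j(\zeta(W))$, the element $\zeta^j(W)$ lies in $\St(j)$ and its section at $v\in L_j$ is $W$ or $W^a$. Which of the two occurs depends on $v$ but not on $W$.

The syllables generate $\Gr$, since $d=\mathsf b^{-1}\mathsf c$ and $a=\mathsf d\,d$. Because $\Gr$ is a torsion group, every element is a positive word in them, and the elements represented by even words form a subgroup. This subgroup contains all squares, so it has finite index. Let $W_1,\ldots,W_p$ be even words generating it. Take $t_{j,i}=\zeta^j(W_i)$, and let $\Theta$ consist of $(W_1,\ldots,W_p)$ and its conjugate by $a$.

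It remains to bound lengths. Give $\mathsf b,\mathsf c,\mathsf d$ the weights $\lam_0^2$, $2\lam_0$, $4$. Since $\lam_0^2+2\lam_0+4=\lam_0^3$, the substitution multiplies the weight of every word by $\lam_0$. Hence $|t_{j,i}|\leq C\lam_0^j$.
\end{proof}

As $\lam_0>2$, Theorem \ref{thrm:length} applies to $\Gr$ with $\Lambda=\lam_0$.

\begin{proof}[Proof of Theorem \ref{thrm:growth}]
The upper bound is Bartholdi's theorem \cite{Bar98}. For the lower bound fix $y\in K$ with $y\neq1$. The $2^{2^k}$ elements $T*y$, $T\subseteq L_k$, are distinct. By Theorem \ref{thrm:length} they have length at most $C\lam_0^k$. Since $2^k=(\lam_0^k)^{\alpha_0}$, we get $\log|B(r)|\geq cr^{\alpha_0}$ for all $r\geq1$.
\end{proof}

For the lower bound on speed we need a converse to Theorem \ref{thrm:length}. It is due to Bartholdi \cite{Bar98}, and we recall the proof.

\begin{lemma}\label{lem:contraction}
For all $g\in\Gr$ and $k\geq0$ we have $2^{-k}\sum_{v\in L_k}|g_v|\leq C(\lam_0^{-k}|g|+1)$.
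\end{lemma}

\begin{proof}
The number $\eta=2/\lam_0$ satisfies $\eta^3+\eta^2+\eta=2$. Give $a,b,c,d$ the weights $1-\eta^3$, $\eta^3$, $1-\eta^2$, $1-\eta$, and let $\|\cdot\|$ be the weighted word length. The last three weights satisfy the triangle inequalities. So each element has a minimal word which alternates between $a$ and $\{b,c,d\}$.

For $x\in\{b,c,d\}$, the weights of the two sections of $x$ add up to $\eta$ times the weight of the word $ax$. Hence $\|g_0\|+\|g_1\|\leq\eta(\|g\|+1)$. Iteration gives $\sum_{v\in L_k}\|g_v\|\leq\eta^k\|g\|+C2^k$, and $\|\cdot\|$ is comparable to $|\cdot|$.
\end{proof}

\section{The Hanoi towers group}\label{sec:hanoi}

The group $\Ha$ acts on the ternary tree and is generated by three involutions $a_0,a_1,a_2$. The generator $a_i$ fixes the letter $i$, with section $a_i$, and exchanges the other two letters, with trivial sections. It is transitive on each level, as the description of the Schreier graphs in Section \ref{sec:schreier} shows.

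Let $K=[\Ha,\Ha]$. This subgroup has finite index and is normally generated by the elements $x_{ij}=[a_i,a_j]=(a_ia_j)^2$. Its branching is well known \cite{GS,BSZ}. Its abelianization is infinite \cite{BSZ}, so property (A) needs an argument.

\begin{lemma}\label{lem:hanoi}
The group $\Ha$ is regular branch over $K$, the subgroup $K$ has property (A), and $\Ha$ has diagonals of rate $3$.
\end{lemma}

\begin{proof}
Let $\{i,j,l\}=\{0,1,2\}$. The element $a_j^{a_l}$ fixes $i$, with section $a_j$, and exchanges $j$ and $l$, with both sections equal to $a_l$. So $a_ia_j^{a_l}$ fixes $L_1$, with section $a_ia_j$ at $i$ and $a_l$ at $j$ and $l$. Squaring gives
\begin{align}\label{eqn:hanoi_branch}
i*x_{ij}=[a_i,a_j^{a_l}].
\end{align}
Conjugating by $a_l$ and by $a_j$ gives $j*x_{ij}$ and $l*x_{ij}$. The sections at $i$ of the stabilizer of $i$ include all three generators. By \eqref{eqn:conj}, it follows that $i*K\leq K$.

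Let $M=K/[K,K]$, and let $\bar M$ be its quotient by the torsion subgroup. Conjugation makes $\Ha$ act on both, through the abelian group $\Ha/K$. The product $a_la_ia_j$ fixes $i$ with trivial section, so it centralizes $i*K$. All orderings of this product act in the same way on $M$. Thus $a_0a_1a_2$ fixes the image of $K\times K\times K$ in $M$. This image has finite index, so $a_0a_1a_2$ acts trivially on $\bar M$. Since $a_i$ and $a_j$ invert $x_{ij}$, we conclude that $a_l$ fixes the class $\bar x_{ij}\in\bar M$. In particular, every conjugate of $x_{ij}$ has class $\pm\bar x_{ij}$.

We have $a_j^{a_l}=a_jx_{jl}$, so \eqref{eqn:hanoi_branch} reads
\begin{align*}
i*x_{ij}=[a_i,x_{jl}]\;x_{ij}^{\,x_{jl}}.
\end{align*}
The first factor vanishes in $\bar M$, because $a_i$ fixes $\bar x_{jl}$. Hence $i*x_{ij}$ has class $\bar x_{ij}$, and its conjugates $j*x_{ij}$ and $l*x_{ij}$ have class $\pm\bar x_{ij}$.

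The three homomorphisms $g\mapsto i*g$ induce endomorphisms of $M$ and of $\bar M$. We have shown that they preserve the set $\{0,\pm\bar x_{01},\pm\bar x_{02},\pm\bar x_{12}\}$. They therefore preserve its preimage $F$ in $M$, which is finite. Let $Z$ consist of finitely many conjugates of the $x_{ij}$ which generate $K$, a representative of each element of $F$, and the inverses of all these. The image of $Z$ in $M$ is $F$, so (A) holds.

Finally, $a_ia_j$ permutes the letters cyclically, $i\to l\to j\to i$, with sections $a_i$, $a_j$, $1$ respectively. Its cube fixes $L_1$ and has sections $(a_ia_j)^{\pm1}$. By induction $(a_ia_j)^{3^k}$ fixes $L_k$ and has sections $(a_ia_j)^{\pm1}$ there. Take $t_{k,1}=(a_0a_1)^{3^k}$ and $t_{k,2}=(a_1a_2)^{3^k}$. There are at most four types. Each generates the subgroup of words of even length, which has index at most $2$.
\end{proof}

Thus Theorem \ref{thrm:length} applies to $\Ha$ with any $\Lambda>3$. Each generator has just one non-trivial section on each level, and that section is a generator. So \eqref{eqn:section} also gives
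\begin{align}\label{eqn:hanoi_contraction}
\sum_{v\in L_k}|g_v|\leq|g|.
\end{align}

\section{Schreier graphs and the rate of escape}\label{sec:walk}

We now estimate the sections of $X_n$, treating the two groups together. Word length is taken with respect to the standard generators, and constants may depend on $\mu$. Set
\begin{align*}
(q,\rho,\lam)=(2,2,\lam_0)\ \text{ for }\Gr,\qquad (q,\rho,\lam)=(3,5/3,3)\ \text{ for }\Ha,
\end{align*}
and let
\begin{align*}
\tau=q\rho,\qquad\gamma=\frac{\log q}{\log\tau},\qquad\beta=\frac{\log\lam}{\log\tau}.
\end{align*}
So $\beta=\beta_0$ for $\Gr$ and $\beta=\log3/\log5$ for $\Ha$. We use the basic theory of electrical networks as presented in \cite[Chapter 2]{LyP}.

\subsection{The Schreier graphs}\label{sec:schreier}

Let $\Gamma_k$ be the simple graph on $L_k$ in which two distinct vertices are adjacent if a standard generator exchanges them. Each edge has unit resistance.

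For $\Gr$, call $1^k$ and $1^{k-1}0$ the \emph{posts} of $\Gamma_k$, and attach to them the subgroups $\{1,b,c,d\}$ and $\{1,a\}$ respectively. For $\Ha$, the posts are the vertices $i^k$, with subgroups $\{1,a_i\}$. The following properties hold for $k\geq1$.
\begin{enumerate}
\item[(S1)] The section of a generator at a post lies in the attached subgroup. Its sections at the other vertices of $L_k$ are trivial.
\item[(S2)] For $j\leq k$, each cell $L_ju$, $u\in L_{k-j}$, carries a copy of $\Gamma_j$. The effective resistance between any two vertices of $\Gamma_j$ is at most $C\rho^j$.
\item[(S3)] The effective resistance in $\Gamma_k$ between one post and the set of the other posts is at least $c\rho^k$.
\end{enumerate}

Property (S1) is read off from the definitions. A generator which moves a vertex has trivial section there, and this gives the first part of (S2).

For $\Gr$, the graph $\Gamma_{k+1}$ consists of two copies of $\Gamma_k$ joined by the edge $\{1^{k-1}00,1^{k-1}01\}$. By induction $\Gamma_k$ is a path whose ends are the posts. This proves (S2) and (S3).

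For $\Ha$, the graph $\Gamma_{k+1}$ consists of three copies of $\Gamma_k$ joined by the three edges $\{i^kj,i^kl\}$, where $\{i,j,l\}=\{0,1,2\}$. Seen from its posts, $\Gamma_k$ is equivalent to a star with three arms of equal resistance $r_k$. The star--triangle transformation gives $r_{k+1}=r_k+(2r_k+1)/3$, with $r_1=1/3$. So $r_k=(\rho^k-1)/2$, which proves (S3). If $d_k$ is the largest resistance between a vertex and a post, then the triangle inequality for resistance gives $d_{k+1}\leq d_k+1+2r_k$. This proves (S2).

\subsection{Two estimates for the induced chain}

For $v\in L_k$ the process $v\cdot X_n$ is a symmetric Markov chain on $L_k$. Denote its transition operator by $P$, its transition probabilities by $p_n$, and its Dirichlet form by
\begin{align*}
\mathcal E(f)=\frac12\sum_{g}\mu(g)\|\nabla_gf\|_2^2,\qquad \nabla_gf(v)=f(v\cdot g)-f(v).
\end{align*}
We have $\|\nabla_{gh}f\|_2\leq\|\nabla_gf\|_2+\|\nabla_hf\|_2$. Since $\mu$ is adapted, $\mathcal E$ is therefore comparable to the energy form of $\Gamma_k$, uniformly in $k$.

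\begin{lemma}\label{lem:heat}
For all $k,n\geq1$ and $u,v\in L_k$ we have $p_n(v,u)\leq C(n^{-\gamma}+q^{-k})$.
\end{lemma}

\begin{proof}
Let $1\leq j\leq k$. By (S2), the squared oscillation of a function $f$ on a cell of size $q^j$ is at most $C\rho^j$ times its energy on that cell. Comparing $f$ with its mean on each cell and summing over cells gives
\begin{align*}
\|f\|_2^2\leq C\tau^j\mathcal E(f)+q^{-j}\|f\|_1^2.
\end{align*}
Apply this to $h_t=e^{-t(I-P)}\delta_v$, and put $J(t)=\|h_t\|_2^2$. Then
\begin{align*}
J'(t)=-2\mathcal E(h_t)\leq-c\tau^{-j}\big(J(t)-q^{-j}\big).
\end{align*}
So $J$ falls from at most $2q^{-(j-1)}$ to at most $2q^{-j}$ within time $C\tau^j$. As $J(0)=1$ and $\tau^\gamma=q$, we obtain $J(t)\leq C(t^{-\gamma}+q^{-k})$.

To pass to discrete time, note that $J(m/4)=\E\,p_N(v,v)$, where $N$ is Poisson with mean $m/2$. With probability at least $1/4$, the variable $N$ is even and at most $2m$. Since $p_{2m}(v,v)$ is non-increasing in $m$, this gives $p_{2m}(v,v)\leq4J(m/4)$. Finally, $p_n(v,u)\leq\max_wp_{2\lfloor n/2\rfloor}(w,w)$ by the Cauchy--Schwarz inequality.
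\end{proof}

\begin{lemma}\label{lem:sections}
There are $k_0$ and $C_1$ such that, for all $k\geq k_0$, $v\in L_k$, $n\geq1$ and all integers $N\geq C_1n\tau^{-k}$,
\begin{align*}
\Prob\big(|(X_n)_v|>N\big)\leq e^{-N/8}.
\end{align*}
\end{lemma}

\begin{proof}
Let $R$ be the largest length of an element in the support of $\mu$. Let $U_i$ be the ball of radius $R$ in $\Gamma_k$ about the $i$th post, and put $U=\bigcup_iU_i$.

By (S3) there is a function $f$ of energy at most $C\rho^{-k}$ which equals $1$ at the $i$th post and $0$ at the others. For large $k$ this forces $f\geq3/4$ on $U_i$ and $f\leq1/4$ on the other balls. So the balls are disjoint. Moreover, the truncation of $2f-1/2$ to $[0,1]$ equals $1$ on $U_i$ and $0$ on $U\setminus U_i$. For $u\in U_i$, let $e(u)$ be the probability that the chain started at $u$ makes its next visit to $U$ outside $U_i$. The Dirichlet principle gives
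\begin{align*}
\sum_{u\in U_i}e(u)\leq C\rho^{-k}.
\end{align*}

Start the chain anywhere in $U_i$, and let $T=\delta\tau^k$. Decompose according to the last visit to $U_i$ before the chain hits $U\setminus U_i$, and use Lemma \ref{lem:heat}. The probability of hitting $U\setminus U_i$ by time $T$ is at most
\begin{align*}
C\rho^{-k}\big(1+T^{1-\gamma}+Tq^{-k}\big)=C\big(\rho^{-k}+\delta^{1-\gamma}+\delta\big).
\end{align*}
Fix $\delta>0$ and $k_0$ so that this is at most $1/2$ for $k\geq k_0$.

Now write $v_t=v\cdot X_t$. Let $\sigma_0$ be the first time at which $v_t\in U$. Let $\sigma_{m+1}$ be the first time after $\sigma_m$ at which the chain lies in one of the balls other than the one containing $v_{\sigma_m}$. By \eqref{eqn:section},
\begin{align*}
(X_n)_v=(\xi_1)_{v_0}(\xi_2)_{v_1}\cdots(\xi_n)_{v_{n-1}}.
\end{align*}
Spell each step as a word of length at most $R$ and use (S1). The factor $(\xi_{t+1})_{v_t}$ is trivial if $v_t\notin U$, and it lies in the subgroup attached to the $i$th post if $v_t\in U_i$. So the factors with $\sigma_m\leq t<\sigma_{m+1}$ multiply to an element of length at most $1$.

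Consequently $|(X_n)_v|>N$ implies $\sigma_N<n$. In that case fewer than $n/T$ of the first $N$ gaps $\sigma_{m+1}-\sigma_m$ exceed $T$. By the strong Markov property, each gap exceeds $T$ with conditional probability at least $1/2$. For $N\geq4n/T$, comparison with a binomial variable and Hoeffding's inequality bound the probability by $e^{-N/8}$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thrm:speed} and \ref{thrm:hanoi}]
We begin with the upper bounds. Take $\Lambda=\lam_0$ for $\Gr$, and any $\Lambda\in(3,5)$ for $\Ha$. Put $\beta'=\log\Lambda/\log\tau$. For large $n$ choose $k$ with
\begin{align*}
\tau^k\leq n/\log n<\tau^{k+1}.
\end{align*}
Apply Lemma \ref{lem:sections} with $N=\lceil C\log n\rceil$ for a large constant $C$, and sum over the $q^k\leq n$ vertices of $L_k$. With probability at least $1-n^{-2}$, all sections of $X_n$ on level $k$ have length at most $N$. On this event Theorem \ref{thrm:length} gives
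\begin{align}\label{eqn:upper}
|X_n|\leq C\Lambda^k\log n\leq Cn^{\beta'}(\log n)^{1-\beta'}.
\end{align}
Since $|X_n|\leq Rn$ always, the same bound holds for $\E|X_n|$. For $\Gr$ we have $\beta'=\beta_0$. For $\Ha$ we take $\Lambda$ close to $3$.

For the lower bounds, Lemma \ref{lem:contraction} and \eqref{eqn:hanoi_contraction} provide a constant $\ell$ with the following property: if $|g|\leq\lam^k$, then $|g_v|\leq\ell$ for at least half of the vertices $v\in L_k$. Fix $v\in L_k$, and fix a word $u$ so long that $q^{k+|u|}\geq n^\gamma$. If $|g_v|\leq\ell$, then $(vu)\cdot g$ belongs to
\begin{align*}
\{v'(u\cdot h)\ :\ v'\in L_k,\ |h|\leq\ell\},
\end{align*}
a set with at most $|B(\ell)|q^k$ elements. Lemma \ref{lem:heat}, applied on level $k+|u|$, gives $\Prob(|(X_n)_v|\leq\ell)\leq Cq^kn^{-\gamma}$. Averaging over $v$ and using Markov's inequality, we get $\Prob(|X_n|\leq\lam^k)\leq Cq^kn^{-\gamma}$. Hence, for $r\geq1$,
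\begin{align}\label{eqn:lower}
\Prob(|X_n|\leq r)\leq C\Big(\frac{r}{n^{\beta}}\Big)^{\log q/\log\lam}.
\end{align}
Taking $r$ to be a small multiple of $n^\beta$ shows that $\E|X_n|\geq cn^\beta$.
\end{proof}

\section{Summary and examples}

In both groups the speed exponent is the ratio of two quantities. The walk needs about $\tau^k$ steps to randomize level $k$, and writing down the result takes $\lam^{k+o(k)}$ letters. The estimates \eqref{eqn:upper} and \eqref{eqn:lower}, with the Borel--Cantelli lemma, also describe the trajectories.

\begin{cor}
For every adapted random walk on $\Gr$ or $\Ha$, the ratio $\log|X_n|/\log n$ tends to $\beta$ in probability, and its upper limit is almost surely $\beta$.
\end{cor}

\subsection{Finite quotients}

Bradford \cite{Bra} gave polylogarithmic bounds, valid for all generating sets, on the diameters of the groups $\Gr/\St(k)$. For the image of a fixed generating set of $\Gr$ we obtain the exact order.

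\begin{cor}
The diameter of $\Gr/\St(k)$ lies between $c\lam_0^k$ and $C\lam_0^k$ for all $k\geq1$.
\end{cor}

\begin{proof}
The element $g^{(k)}$ from the proof of Theorem \ref{thrm:length} belongs to $\Gr$, agrees with $g$ on $L_k$, and has sections of bounded length there. So its length is at most $C\lam_0^k$.

Conversely, fix $m$ and $y\in K\setminus\St(m)$. For $k\geq m$ the elements $T*y$, $T\subseteq L_{k-m}$, are distinct modulo $\St(k)$. The upper bound in Theorem \ref{thrm:growth} then shows that the diameter is at least $c\,2^{k/\alpha_0}=c\lam_0^k$.
\end{proof}

\subsection{What remains open}

Theorem \ref{thrm:growth} is sharp up to constants, but Theorems \ref{thrm:speed} and \ref{thrm:hanoi} are not. We have not proved that $\E|X_n|$ is comparable to $n^\beta$, which is the meaning of \emph{displacement exponent} in \cite{Tho}. For $\Gr$ the logarithm appears because Theorem \ref{thrm:length} charges for the longest section on a level rather than a typical one. We expect that it can be removed. For $\Ha$ there is a further loss, because $\lam=q$ is the borderline case of \eqref{eqn:recursion}.

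\begin{thebibliography}{AAMV16}

\bibitem[AAMV16]{AAMV} G. Amir, O. Angel, N. Matte Bon and B. Vir\'ag, \emph{The Liouville property for groups acting on rooted trees}, Ann. Inst. Henri Poincar\'e Probab. Stat. 52 (2016).

\bibitem[AV17]{AV} G. Amir and B. Vir\'ag, \emph{Speed exponents of random walks on groups}, Int. Math. Res. Not. (2017), 2567--2598.

\bibitem[Bar98]{Bar98} L. Bartholdi, \emph{The growth of Grigorchuk's torsion group}, Int. Math. Res. Not. (1998), 1049--1054.

\bibitem[Bar01]{Bar01} L. Bartholdi, \emph{Lower bounds on the growth of a group acting on the binary rooted tree}, Internat. J. Algebra Comput. 11 (2001).

\bibitem[BE12]{BE} L. Bartholdi and A. Erschler, \emph{Growth of permutational extensions}, Invent. Math. 189 (2012).

\bibitem[BSZ12]{BSZ} L. Bartholdi, O. Siegenthaler and P. Zalesskii, \emph{The congruence subgroup problem for branch groups}, Israel J. Math. 187 (2012).

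\bibitem[BV05]{BV} L. Bartholdi and B. Vir\'ag, \emph{Amenability via random walks}, Duke Math. J. 130 (2005).

\bibitem[Bra17]{Bra} H. Bradford, \emph{Uniform diameter bounds in branch groups}, arXiv preprint (2017).

\bibitem[BTZ26]{BTZ} J. Brieussel, R. Tessera and T. Zheng, \emph{Concentration inequalities for maximal displacement of random walks on groups of polynomial growth}, arXiv:2601.19417.

\bibitem[BZ21]{BZ} J. Brieussel and T. Zheng, \emph{Speed of random walks, isoperimetry and compression of finitely generated groups}, Ann. of Math. 193 (2021).

\bibitem[EZ20]{EZ} A. Erschler and T. Zheng, \emph{Growth of periodic Grigorchuk groups}, Invent. Math. 219 (2020).

\bibitem[Gri84]{Gri84} R. I. Grigorchuk, \emph{Degrees of growth of finitely generated groups and the theory of invariant means}, Izv. Akad. Nauk SSSR Ser. Mat. 48 (1984).

\bibitem[Gri00]{Gri00} R. I. Grigorchuk, \emph{Just infinite branch groups}, in New Horizons in pro-$p$ Groups, Birkh\"auser, 2000.

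\bibitem[G\v S06]{GS} R. Grigorchuk and Z. \v Suni\'c, \emph{Asymptotic aspects of Schreier graphs and Hanoi Towers groups}, C. R. Math. Acad. Sci. Paris 342 (2006).

\bibitem[dlH00]{dlH} P. de la Harpe, \emph{Topics in Geometric Group Theory}, University of Chicago Press, 2000.

\bibitem[LP13]{LP} J. R. Lee and Y. Peres, \emph{Harmonic maps on amenable groups and a diffusive lower bound for random walks}, Ann. Probab. 41 (2013).

\bibitem[Leo01]{Leo} Yu. G. Leonov, \emph{A lower bound for the growth of a 3-generator 2-group}, Sb. Math. 192 (2001).

\bibitem[LP16]{LyP} R. Lyons and Y. Peres, \emph{Probability on Trees and Networks}, Cambridge University Press, 2016.

\bibitem[MNZ23]{MNZ} N. Matte Bon, V. Nekrashevych and T. Zheng, \emph{Liouville property for groups and conformal dimension}, arXiv preprint (2023).

\bibitem[PZ16]{PZ} Y. Peres and T. Zheng, \emph{On groups, slow heat kernel decay yields Liouville property and sharp entropy bounds}, arXiv:1609.05174.

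\bibitem[Tho10]{Tho} R. Thompson, \emph{The rate of escape of random walks on polycyclic and metabelian groups}, arXiv:1010.0983.

\end{thebibliography}

\end{document}
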